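\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,margin=1in]{geometry}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\roof}{roof}
\DeclareMathOperator{\base}{base}
\DeclareMathOperator{\Br}{Br}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{eg}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{notn}{Notation}

\title{Simple modules for centraliser algebras of symmetric groups and Iwahori--Hecke algebras}
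\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
2020 Mathematics subject classification: 20C08, 20C30, 05E10
\end{center}

\begin{abstract}
Let $\mathscr{C}_{l,n}$ be the centraliser of $\mathscr{H}_l$ in the Iwahori--Hecke algebra $\mathscr{H}_n$ of the symmetric group, in quantum characteristic $e\geqslant2$. We classify the simple $\mathscr{C}_{l,n}$-modules for all $l\leqslant n$ and over any field, solving a problem of Ellers and Murray. They are the heads of the skew Specht modules $S^{\lambda/\mu}$, where $(\lambda,\mu)$ is a Kleshchev bipartition of charge $(0,0)$ with $|\lambda|=n-ek$ and $|\mu|=l-ek$ for some $k\geqslant0$. We work with Khovanov--Lauda--Rouquier algebras and with residue sequences which pass through an $e$-core. Along the way we prove a conjecture of Allen, Isaac, Moscariello, Muth, Uwase and Walton on the simple modules for KLR algebras of affine type $A$.
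\end{abstract}

\section{Introduction}

Write $\mathscr{H}_n=\mathscr{H}_{\F,q}(\Sym_n)$ for the Iwahori--Hecke algebra of the symmetric group over a field $\F$; the case $q=1$ is the group algebra. For $l\leqslant n$, restriction from $\mathscr{H}_n$ to $\mathscr{H}_l$ is governed by the centraliser algebra
\[\mathscr{C}_{l,n}=\{x\in\mathscr{H}_n \mid xh=hx\text{ for all }h\in\mathscr{H}_l\}.\]
When $\mathscr{H}_n$ is semisimple, the simple $\mathscr{C}_{l,n}$-modules are indexed by the pairs of partitions $\mu\subseteq\lambda$ of $l$ and $n$. We are interested in what replaces this in finite quantum characteristic $e$. At the two extremes the answer is classical. For $l=0$ the simple modules are indexed by the $e$-restricted partitions of $n$, and for $l=n$ they are indexed by the $e$-cores of the partitions of $n$.

Ellers and Murray began the modular theory of these algebras, for $q=1$, in the course of a programme aimed at analogues of Alperin's weight conjecture (see \cite{em1,dem}). In \cite{em2} they set the problems of finding the simple modules, the blocks and the decomposition matrices. They treated $n-l=1$ in \cite{em1} and $n-l\leqslant3$ in \cite{em2}. More recently, Fayers and Putignano \cite{fp} studied the blocks in which no residue of $\lambda/\mu$ is repeated.

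A related question comes from Khovanov--Lauda--Rouquier (KLR) algebras of type $A_{e-1}^{(1)}$. Muth \cite{muth} defined skew Specht modules $S^{\lambda/\mu}$ for these algebras, and Muth, Nicewicz, Speyer and Sutton \cite{mnss} used cuspidal systems to realise the simple modules as heads of certain skew Specht modules. Allen, Isaac, Moscariello, Muth, Uwase and Walton \cite{aim} gave another such realisation when $e=2$. They conjectured that, for every $e$ and every field, $S^{\lambda/\mu}$ has a simple head whenever $(\lambda,\mu)$ is a Kleshchev bipartition with equal charges, and that these heads form a complete, though redundant, list of simple modules.

In this paper we prove that conjecture and determine the redundancy: each simple module appears exactly once for each choice of the $e$-core of $\mu$ (Theorem \ref{complete}). We then classify the simple $\mathscr{C}_{l,n}$-modules for all $l$ and $n$ (Theorem \ref{main}). For symmetric groups we also find their defect groups.

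Our KLR setting is that of Speyer's treatment of hook Specht modules \cite{sp}. He passes to the KLR algebra by the Brundan--Kleshchev isomorphism, controls endomorphisms through the weight space of one well-chosen residue sequence, and moves between families of modules by $i$-induction and $i$-restriction. We apply similar tools to the induction functor itself. The residue sequences that we choose are those which pass through an $e$-core.

Our answer has antecedents in Lie theory. It resembles van der Kallen's filtration of the coordinate ring of a Borel subgroup \cite{vdk}, and Kashiwara's Peter--Weyl decomposition of the crystal of a modified quantum group \cite{kash}. We do not use either result.

In section 2, we fix notation and state the known results that we need.

In section 3, we recall the description of Kleshchev bipartitions by cores due to Ariki, Kreiman and Tsuchioka, and interpret it in terms of projective modules.

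In section 4, we show that a KLR algebra accounts for the centraliser algebra modulo its radical.

In section 5, we show that $S^{\lambda/\mu}$ has a simple head when $(\lambda,\mu)$ is Kleshchev.

In section 6, we compute the crystal operators on these heads and deduce that every simple module is one of them.

Section 7 returns to $\mathscr{C}_{l,n}$ and completes the classification.

\section{KLR algebras and their skew Specht modules}

Throughout, $\F$ is any field, $e\geqslant2$ and $I=\Z/e\Z$. Modules are finite-dimensional and we usually ignore gradings. We write $X\mid Y$ if $X$ is isomorphic to a direct summand of $Y$.

\subsection{Contents and KLR algebras}

The \emph{residue} of a node $(r,c)$ is $c-r\in I$. The \emph{content} $\cont\lambda$ of a partition, or of a skew diagram, is $\sum_i\beta_i\alpha_i$, where $\beta_i$ counts the nodes of residue $i$ and $\{\alpha_i\}$ is the standard basis of $\Z^I$. Put $\delta=\sum_i\alpha_i$. For any $\beta=\sum_i\beta_i\alpha_i\in\Z^I$ put $|\beta|=\sum_i\beta_i$ and
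\[w(\beta)=\beta_0-\tfrac12\sum_{i\in I}(\beta_i-\beta_{i+1})^2,\qquad r_i(\beta)=[i=0]+\beta_{i-1}+\beta_{i+1}-2\beta_i,\]
where $[i=0]$ is $1$ if $i=0$ and $0$ otherwise.

We call $w(\beta)$ the \emph{weight} of $\beta$. Recall that $\beta$ is the content of a partition if and only if $w(\beta)\geqslant0$, and that $\beta-w(\beta)\delta$ is always the content of a unique $e$-core $\kappa(\beta)$. For a partition of content $\beta$, the number of addable $i$-nodes minus the number of removable $i$-nodes is $r_i(\beta)$. A core never has $i$-nodes of both kinds. Note that
\begin{equation}\label{weights}
w(\beta+\delta)=w(\beta)+1,\qquad r_i(\beta+\delta)=r_i(\beta),\qquad w(\beta-s\alpha_i)=w(\beta)-s(r_i(\beta)+s).
\end{equation}

For $\theta\in\Z_{\geqslant0}^I$, let $I^\theta$ be the set of residue sequences of content $\theta$. Let $R_\theta$ be the KLR algebra of type $A_{e-1}^{(1)}$ over $\F$, with generators $e(\bi)$ $(\bi\in I^\theta)$, $y_r$, $\psi_r$ and the relations of \cite{kmr}. By a \emph{simple} $R_\theta$-module we always mean one on which the $y_r$ act nilpotently. These are the graded simple modules with the grading forgotten. We call $\bi$ a \emph{residue sequence of} a module $L$ if $e(\bi)L\neq0$. The identity of $R_\beta\otimes R_\theta\subseteq R_{\beta+\theta}$ is denoted by $1_{\beta,\theta}$.

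Let $H_\beta$ be the quotient of $R_\beta$ by $y_1$ and all $e(\bi)$ with $i_1\neq0$. It is non-zero exactly when $w(\beta)\geqslant0$, and we set $H_\beta=0$ if $\beta$ has a negative coordinate.

\begin{thm}[\cite{bk1}]\label{bk}
If $\mathscr{H}_n$ has quantum characteristic $e$, then $\mathscr{H}_n\cong\bigoplus_{|\beta|=n}H_\beta$. Under this isomorphism $\mathscr{H}_l$ is the subalgebra generated on the first $l$ strands.
\end{thm}

\subsection{Specht modules}

We write $S^\lambda$ for the row Specht module of \cite{kmr}, and $S^{\lambda/\mu}$ for the skew Specht module of \cite{muth}. For (S1) see \cite{bk2,hm}, and \cite{evm} for arbitrary $e$ and $\F$; (S2) is proved in \cite{muth}.

\begin{enumerate}[label=(S\arabic*)]
\item If $w(\beta)\geqslant0$, then $H_\beta$ is an indecomposable symmetric cellular algebra, with cell modules $S^\lambda$ for $\cont\lambda=\beta$. Its simple modules are the heads $D^\mu$ of the $S^\mu$ with $\mu$ $e$-restricted. We have $[S^\mu:D^\mu]=1$, and $[S^\nu:D^\mu]=0$ unless $\nu\trianglerighteq\mu$.
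\item If $\cont\lambda=\beta+\theta$, then $1_{\beta,\theta}S^\lambda$ has an $H_\beta\otimes R_\theta$-filtration with one factor $S^\nu\boxtimes S^{\lambda/\nu}$ for each $\nu\subseteq\lambda$ of content $\beta$. More dominant partitions $\nu$ occur lower in the filtration. The dimension of $e(\bi)S^{\lambda/\nu}$ is the number of standard $\lambda/\nu$-tableaux with residue sequence $\bi$.
\end{enumerate}

In particular, each central element of $H_\beta$ is a scalar plus a nilpotent element. If $\kappa$ is a core, then $H_{\cont\kappa}$ is a matrix algebra with simple module $S^\kappa$. We write $P^\mu$ for the projective cover of $D^\mu$.

\subsection{Induction and restriction}

Let $E_i$ and $F_i$ be the $i$-restriction and $i$-induction functors between the categories $H_\beta$-mod. They are exact and biadjoint. For $\bi=(i_1,\dots,i_m)$, put $F_\bi=F_{i_m}\cdots F_{i_1}$ and $E_\bi=E_{i_1}\cdots E_{i_m}$.

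The $e$-restricted partitions form the crystal $B(\Lambda_0)$, with operators $\te_i,\tf_i$ and string lengths $\eps_i,\varphi_i$ satisfying $\varphi_i(\mu)-\eps_i(\mu)=r_i(\cont\mu)$. The modular branching rule \cite{bk2,evm} gives the following.

\begin{enumerate}[label=(S\arabic*),start=3]
\item $E_i^sD^\mu\neq0$ if and only if $s\leqslant\eps_i(\mu)$, and then $D^{\te_i^s\mu}$ is a composition factor. Likewise $F_i^sD^\mu\neq0$ if and only if $s\leqslant\varphi_i(\mu)$, and then $D^{\tf_i^s\mu}$ is a composition factor. By adjunction, $P^{\tf_i^s\mu}\mid F_i^sP^\mu$ and $P^{\te_i^s\mu}\mid E_i^sP^\mu$.
\end{enumerate}

A \emph{word} is a composite of functors $E_i$ and $F_i$, applied to a specified category $H_\beta$-mod. It \emph{visits} the contents of the categories that it passes through, including the first and the last. The empty word is $\Id_\beta$. Words are given by finite-dimensional bimodules, so the Krull--Schmidt theorem applies to them.

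These functors give a $2$-representation of the Kac--Moody $2$-category of \cite{kl3,rou}, by \cite{kk,web} together with \cite{cl,bru}. We call a natural transformation between direct sums of words \emph{diagrammatic} if it is the image of a $2$-morphism. We need three facts.

\begin{enumerate}[label=(F\arabic*)]
\item The units and counits of both adjunctions between $E_i$ and $F_i$ are diagrammatic.
\item On $H_\beta$-mod, with $r=r_i(\beta)$, there are diagrammatic isomorphisms with diagrammatic inverses
\begin{align*}
E_iF_j&\cong F_jE_i&&\text{if }i\neq j,\\
E_iF_i&\cong F_iE_i\oplus\Id_\beta^{\oplus r}&&\text{if }r\geqslant0,\\
F_iE_i&\cong E_iF_i\oplus\Id_\beta^{\oplus(-r)}&&\text{if }r\leqslant0.
\end{align*}
\item \cite[Proposition 3.11]{kl3} For $\bi,\bj\in I^\theta$, the diagrammatic transformations $F_\bi\to F_\bj$ on $H_\beta$-mod are spanned by products of elements of $R_\theta$ with monomials in the bubbles of positive degree. These bubbles act as nilpotent central elements of $H_\beta$.
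\end{enumerate}

\begin{rem}
We use (F2) in two ways. First, it lets us \emph{reorder} a word $W$. That is, the identity of $W$ is a sum of diagrammatic composites $W\to W'\to W$, where $W'$ is obtained by deleting some pairs $E_i,F_i$ and moving the remaining letters $E$ to the right. The same holds with the letters $F$ moved to the right.

Second, suppose $r_i(\beta)=-s<0$. Then (F2) gives $F_iE_i^t\cong E_i^tF_i\oplus(E_i^{t-1})^{\oplus t(s-t+1)}$ on $H_\beta$-mod for $1\leqslant t\leqslant s$, and therefore
\begin{equation}\label{reflect}
\Id_\beta\mid F_i^sE_i^s.
\end{equation}
\end{rem}

\subsection{Crystal operators on simple KLR modules}

Let $L$ be a simple $R_\theta$-module. Define $\eps_i(L)$, respectively $\eps_i^*(L)$, to be the largest $s$ such that some residue sequence of $L$ ends, respectively begins, with $s$ copies of $i$. If $L(i)$ is the simple $R_{\alpha_i}$-module, then the induced modules $L\circ L(i)$ and $L(i)\circ L$ have simple heads $\tf_iL$ and $\tf_i^*L$. For (R1), (R2) and (R4) see \cite{kl1}; for (R3) see \cite[Section 6]{lv} or \cite{kkop}.

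\begin{enumerate}[label=(R\arabic*)]
\item The operator $\tf_i$ increases $\eps_i$ by one, and has an inverse $\te_i$ defined whenever $\eps_i>0$. If $c=\eps_i(L)$, then all $R_{\theta-c\alpha_i}$-composition factors of $1_{\theta-c\alpha_i,c\alpha_i}L$ are isomorphic to $\te_i^cL$. The starred analogues also hold.
\item $\eps_i(\tf_i^*L)\leqslant\eps_i(L)+1$ and $\eps_i^*(\tf_iL)\leqslant\eps_i^*(L)+1$, by the shuffle lemma.
\item $\eps_i(L)+\eps_i^*(L)\geqslant2\theta_i-\theta_{i-1}-\theta_{i+1}$. The right-hand side equals $r_i(\beta)-r_i(\beta+\theta)$ for every $\beta$.
\item The simple $R_\theta$-modules are absolutely simple, and their characters $\bi\mapsto\dim e(\bi)L$ are linearly independent.
\end{enumerate}

Negative powers of a crystal operator denote powers of its inverse.

\section{Kleshchev pairs}

Each vertex $\lambda$ of $B(\Lambda_0)$ corresponds to a Lakshmibai--Seshadri path \cite{lit}. The directions of this path are extremal weights, which we identify with cores. They decrease along the path.

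\begin{defn}
For an $e$-restricted partition $\lambda$, let $\roof(\lambda)$ and $\base(\lambda)$ be the first and last directions of its path. A \emph{Kleshchev pair} is a pair $(\lambda,\mu)$ of $e$-restricted partitions with
\[\roof(\mu)\subseteq\base(\lambda).\]
\end{defn}

Ariki, Kreiman and Tsuchioka \cite{akt} showed that the Kleshchev pairs are exactly the Kleshchev bipartitions of charge $(0,0)$, written with the larger component first. Building on \cite{klmw}, they also showed how to compute both cores on the abacus. Put $J=\{\lambda_k-k\mid k\geqslant1\}$ and $U=\{x\in J\mid x-e\notin J\}$. Repeat the relevant step below until $U$ is empty.
\begin{itemize}
\item For the roof, let $u=\max U$. Replace $u$ by the least $x>u$ such that $x\not\equiv u\pmod e$, $x\notin J$ and $x-e\in J$.
\item For the base, let $u=\min U$. Take the least $x\in J$ such that $x>u-e$ and either $x=u$ or $x+e\notin J$. Replace $x$ by $u-e$.
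\end{itemize}
Thus $\base(\lambda)\subseteq\lambda\subseteq\roof(\lambda)$, with equality throughout if $\lambda$ is a core. In particular, $\mu\subseteq\lambda$ for every Kleshchev pair.

\begin{eg}
Let $e=3$. Then $\roof(2,1)=(3,1)=\base(3,2)$, so $((3,2),(2,1))$ is a Kleshchev pair. On the other hand $\base(2,2,1)=(2)$, so $((2,2,1),(2,1))$ is not.
\end{eg}

\begin{notn}
For a core $\kappa$, let $\kappa^{+i}$ and $\kappa^{-i}$ be the cores obtained by adding all addable $i$-nodes and by removing all removable $i$-nodes. Both operations preserve containment. The \emph{top} of an $i$-string in the crystal is its vertex with $\eps_i=0$, and the \emph{bottom} is its vertex with $\varphi_i=0$.
\end{notn}

The following standard properties come directly from the definition of the root operators on paths \cite{lit,akt}.

\begin{enumerate}[label=(K\arabic*)]
\item The top of the $i$-string through $\mu$ has roof $\roof(\mu)^{-i}$, and all the other vertices of the string have a common roof.
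\item The bottom of the $i$-string through $\lambda$ has base $\base(\lambda)^{+i}$, and all the other vertices of the string have a common base.
\end{enumerate}

\begin{lem}\label{strings}
Let $(\lambda,\mu)$ be a Kleshchev pair.
\begin{enumerate}
\item If $\varphi_i(\lambda)>0$ or $\eps_i(\mu)=0$, then $(\nu,\mu)$ is a Kleshchev pair for every $\nu$ in the $i$-string through $\lambda$.
\item If $\eps_i(\mu)>0$ or $\varphi_i(\lambda)=0$, then $(\lambda,\nu)$ is a Kleshchev pair for every $\nu$ in the $i$-string through $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first part, if $\varphi_i(\lambda)>0$ then $\base(\lambda)\subseteq\base(\nu)$ by (K2). If $\eps_i(\mu)=0$, then
\[\roof(\mu)=\roof(\mu)^{-i}\subseteq\base(\lambda)^{-i}=\base(\nu)^{-i}\subseteq\base(\nu).\]
In the second part, if $\eps_i(\mu)>0$ then $\roof(\nu)\subseteq\roof(\mu)$ by (K1). If $\varphi_i(\lambda)=0$, then
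\[\roof(\nu)\subseteq\roof(\nu)^{+i}=\roof(\mu)^{+i}\subseteq\base(\lambda)^{+i}=\base(\lambda).\qedhere\]
\end{proof}

We next relate the roof and the base to projective modules.

\begin{lem}\label{viacore}
Let $\lambda$ and $\mu$ be $e$-restricted.
\begin{enumerate}
\item $P^\mu\mid E_\bj S^{\roof(\mu)}$ for some $\bj$.
\item If $\kappa\subseteq\base(\lambda)$ is a core, then $P^\lambda\mid F_\bj S^\kappa$ for some $\bj$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first part we use induction on the size of $\rho=\roof(\mu)$. If $\rho$ is empty then so is $\mu$. Otherwise choose $i$ such that $\rho$ has a removable $i$-node. Then $F_iS^\rho=0$. The top $\nu=\te_i^s\mu$ of the $i$-string through $\mu$ has roof $\rho^{-i}$, and $S^{\rho^{-i}}\mid E_i^rS^\rho$ for a suitable $r$. So by induction $P^\nu\mid E_\bj S^\rho$ for some $\bj$, and (S3) gives $P^\mu\mid F_i^sE_\bj S^\rho$. Reordering, we get $P^\mu\mid E_{\bj'}F_i^tS^\rho$ for some $\bj'$ and $t$. Necessarily $t=0$.

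For the second part, say that a module $M$ \emph{reaches} a core $\kappa$ if some $E_\bj M$ is a non-zero $H_{\cont\kappa}$-module. By adjunction, we must show that $D^\lambda$ reaches $\kappa$. Since $S^{\base(\lambda)}$ reaches $\kappa$ by (S2), we may assume that $\kappa=\base(\lambda)$.

We use induction on $|\lambda|$, the empty partition being trivial. Choose $i$ with $\eps_i(\lambda)>0$, and let $\rho$ be the base of the top of the $i$-string through $\lambda$. By induction and (S3), $D^\lambda$ reaches $\rho$, say by $E_\bj$. If $\varphi_i(\lambda)>0$, then $\rho=\kappa$ by (K2).

If $\varphi_i(\lambda)=0$, then $\kappa=\rho^{+i}$ and $F_iD^\lambda=0$. Put $r=|\kappa|-|\rho|$. Then $F_i^rE_\bj D^\lambda$ is a non-zero $H_{\cont\kappa}$-module. By reordering, so is some $E_{\bj'}F_i^tD^\lambda$, and again $t=0$.
\end{proof}

\section{Endomorphisms of the induction functor}

Fix $\beta$ and $\theta$. The functor $F_\theta=\bigoplus_{\bi\in I^\theta}F_\bi$ on $H_\beta$-mod is given by the bimodule $H_{\beta+\theta}1_{\beta,\theta}$.

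\begin{defn}
Let $C=C_{\beta,\theta}$ be the centraliser of the image of $H_\beta$ in $1_{\beta,\theta}H_{\beta+\theta}1_{\beta,\theta}$. Right multiplication identifies $C$ with $\End(F_\theta)^{\mathrm{op}}$. Let $\bar R\subseteq C$ be the image of $R_\theta$, and let $A\supseteq\bar R$ be the subalgebra of diagrammatic endomorphisms. For an idempotent $x$ of $C$ or of $R_\theta$, write $F_\theta x$ for the corresponding summand of $F_\theta$.
\end{defn}

In the setting of Theorem \ref{bk} we have
\begin{equation}\label{sum}
\mathscr{C}_{l,n}\cong\bigoplus_{|\beta|=l,\ |\theta|=n-l}C_{\beta,\theta}.
\end{equation}

To compare $C$ with $\bar R$, we filter natural transformations by weight. Let $\mathcal{I}_k$ be the ideal of those which factor through a direct sum of words, each of which visits a content of weight at most $k$. Thus $\mathcal{I}_{-1}=0$. The next lemma adapts the usual reduction to a highest weight in a $2$-representation, as in \cite{rou}.

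\begin{lem}\label{loops}
Let $k\geqslant0$ and let $Z$ be the centre of $H_{k\delta}$. Let $Y$ be a word ending at $k\delta$, let $X$ be a word starting at $k\delta$, and let $V$ be a word with the same source and target as $XY$. Then the following hold modulo $\mathcal{I}_{k-1}$.
\begin{enumerate}
\item Every transformation $XY\to V$ is a sum of terms $d\circ XzY$, and every transformation $V\to XY$ is a sum of terms $XzY\circ d$, with $d$ diagrammatic and $z\in Z$.
\item For $z\in Z$, the element $XzY$ is central in $\End(XY)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be a word from $k\delta$ to $k\delta$, and reorder it so that the letters $E$ are on the right. Each non-empty word which arises visits some $k\delta-\alpha_i$. This has weight less than $k$ by \eqref{weights}, because $r_i(k\delta)\geqslant0$. Hence
\[1_W\equiv\sum_tu_tv_t\pmod{\mathcal{I}_{k-1}}\]
for some diagrammatic $u_t:\Id_{k\delta}\to W$ and $v_t:W\to\Id_{k\delta}$. Any $g:\Id_{k\delta}\to W$ is therefore congruent to $\sum_tu_tz_t$, where $z_t=v_tg\in\End(\Id_{k\delta})=Z$.

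Let $X^*$ and $Y^*$ be the words adjoint to $X$ and $Y$, and take $W=X^*VY^*$. Consider the adjunction isomorphism
\[\Hom(\Id_{k\delta},W)\longrightarrow\Hom(XY,V).\]
It preserves $\mathcal{I}_{k-1}$. By (F1) it sends $u_t$ to a diagrammatic transformation $d_t$, and it sends $u_tz_t$ to $d_t\circ Xz_tY$. This proves the first statement for maps $XY\to V$. For maps $V\to XY$, apply the same argument to maps $W\to\Id_{k\delta}$, using the other adjunctions.

Now let $V=XY$. Then $W=(X^*X)(YY^*)$ is a composite of two words from $k\delta$ to $k\delta$. Treating these separately, we may take each $u_t$ to be the horizontal composite of maps $\Id_{k\delta}\to X^*X$ and $\Id_{k\delta}\to YY^*$. Then $d_t$ is the horizontal composite of an endomorphism of $X$ and an endomorphism of $Y$, so it commutes with $XzY$ by naturality. As $Z$ is commutative, the second statement follows.
\end{proof}

\begin{prop}\label{radical}
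We have $C\cap\mathcal{I}_0\subseteq A$ and $C=\bar R+\rad C$. Consequently, restriction gives bijections between the simple modules for $C$, $A$ and $\bar R$.
\end{prop}

\begin{proof}
We work in $\End(F_\theta)$, and put $J_k=C\cap\mathcal{I}_k$. Then $J_{-1}=0$, and $J_k=C$ for $k\geqslant w(\beta)$.

Let $\xi$ be a content of weight $k\geqslant0$. If $\kappa(\xi)$ is not empty, then $r_i(\xi)=-s<0$ for some $i$, and $\xi-s\alpha_i$ has weight $k$ and a smaller core. So by repeated use of \eqref{reflect}, $\Id_\xi$ is a summand of a word which visits $k\delta$. It follows that $J_k$ is spanned, modulo $J_{k-1}$, by composites $F_\theta\to XY\to F_\theta$ with $X$ and $Y$ as in Lemma \ref{loops}. By that lemma, it is spanned modulo $J_{k-1}$ by elements
\[x=d\circ XzY\circ d',\]
where $d$ and $d'$ are diagrammatic and $z\in Z$ is either $1$ or nilpotent. If $z=1$ then $x\in A$. When $k=0$ we have $Z=\F$, and so $J_0\subseteq A$.

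Suppose that $z$ is nilpotent. For any endomorphism $c$ of $F_\theta$ we have
\[(xc)^N=d\circ(XzY\circ d'cd)^{N-1}\circ XzY\circ d'c.\]
This lies in $J_{k-1}$ for large $N$, by the second part of Lemma \ref{loops}. So the image of $x$ in $C/J_{k-1}$ lies in the radical, which means that $x\in J_{k-1}+\rad C$.

Hence $J_k\subseteq A+J_{k-1}+\rad C$, and induction gives $C=A+\rad C$. The bubbles in (F3) are central and nilpotent in $C$, so $A\subseteq\bar R+\rad C$. Finally, $\bar R$ and $A$ both map onto $C/\rad C$ with nilpotent kernel, which gives the last statement.
\end{proof}

\begin{rem}
For symmetric groups, the equality $C=\bar R+\rad C$ also follows from Olshanskii's generators for the centraliser; see \cite[Proposition 2.1.1]{kbook}.
\end{rem}

\section{The head of $S^{\lambda/\mu}$}

\begin{defn}
For $e$-restricted partitions $\lambda$ and $\mu$, define a functor on $H_{\cont\mu}$-mod by
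\[\Phi^{\lambda,\mu}(M)=P^\lambda\otimes_\F\Hom(P^\mu,M).\]
\end{defn}

Since $H_{\cont\mu}$ is symmetric, $\Phi^{\lambda,\mu}$ is given by the bimodule $\Hom_\F(P^\mu,P^\lambda)$, which is projective and indecomposable. Every indecomposable projective module is a summand of some $F_\bj S^\varnothing$. So $\Phi^{\lambda,\mu}$ is a summand of a word $F_\bj E_{\bj'}$ which visits the content $0$.

For the rest of this section $(\lambda,\mu)$ is a Kleshchev pair, $\beta=\cont\mu$ and $\theta=\cont(\lambda/\mu)$. We now single out the residue sequence which will control $S^{\lambda/\mu}$.

\begin{lem}\label{summand}
There is a sequence $\bi\in I^\theta$ such that the word $F_\bi$ on $H_\beta$-mod visits a content of weight $0$ and $\Phi^{\lambda,\mu}\mid F_\bi$.
\end{lem}

\begin{proof}
Let $\kappa=\roof(\mu)$. By Lemma \ref{viacore}, there are $\bi'$ and $\bi''$ with $P^\mu\mid E_{\bi'}S^\kappa$ and $P^\lambda\mid F_{\bi''}S^\kappa$. Let $\bi$ be $\bi'$ followed by $\bi''$. As $H_{\cont\kappa}$ is a matrix algebra, there are isomorphisms
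\[F_\bi M\cong F_{\bi''}S^\kappa\otimes_\F\Hom(S^\kappa,F_{\bi'}M)\cong F_{\bi''}S^\kappa\otimes_\F\Hom(E_{\bi'}S^\kappa,M),\]
natural in $M$. The result follows.
\end{proof}

\begin{prop}\label{head}
The $R_\theta$-module $S^{\lambda/\mu}$ has a simple head $D^{\lambda/\mu}$, which is the restriction of a simple $C_{\beta,\theta}$-module. Moreover, for any idempotent $x$ of $C_{\beta,\theta}$ or of $R_\theta$,
\begin{equation}\label{test}
xD^{\lambda/\mu}\neq0\quad\Longleftrightarrow\quad\Phi^{\lambda,\mu}\mid F_\theta x.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{summand}, there is a primitive idempotent $f\in C$ with $F_\theta f\cong\Phi^{\lambda,\mu}$. Let $D^{\lambda/\mu}$ be the head of the $C$-module $Cf$. Then \eqref{test} holds by the usual correspondence between the summands of an object and the simple modules for its endomorphism algebra.

The idempotent $f$ lies in $\mathcal{I}_0$. So $Cf\subseteq A$ by Proposition \ref{radical}, and $Cf=Af$ is an indecomposable projective $A$-module with head $D^{\lambda/\mu}$. Evaluating bimodule homomorphisms at $1_{\beta,\theta}$ gives isomorphisms of $C$-modules
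\[Cf\cong\Hom\bigl(H_{\beta+\theta}1_{\beta,\theta},\,\Hom_\F(P^\mu,P^\lambda)\bigr)\cong\Hom_{H_\beta}(P^\mu,1_{\beta,\theta}P^\lambda).\]
Since $P^\lambda$ maps onto $S^\lambda$, the module $Cf$ maps onto $\Hom_{H_\beta}(P^\mu,1_{\beta,\theta}S^\lambda)$.

Now apply the exact functor $\Hom_{H_\beta}(P^\mu,-)$ to the filtration in (S2). A partition $\nu$ which occurs above $\mu$ does not dominate $\mu$, so its factor is sent to zero by (S1). We obtain a surjection
\[Af\longrightarrow\Hom_{H_\beta}(P^\mu,S^\mu)\otimes_\F S^{\lambda/\mu}\cong S^{\lambda/\mu}.\]
It commutes with $R_\theta$ and with the centre of $H_\beta$, so by (F3) it makes $S^{\lambda/\mu}$ a quotient $A$-module of $Af$. The bubbles act as zero on this quotient, because they are nilpotent and $\Hom_{H_\beta}(P^\mu,S^\mu)$ is one-dimensional. So the $A$-submodules of $S^{\lambda/\mu}$ are its $R_\theta$-submodules, and its head is $D^{\lambda/\mu}$.
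\end{proof}

To tell these heads apart, we record the smallest weight met along a residue sequence.

\begin{defn}
For a simple $R_\theta$-module $L$ and any $\gamma\in\Z^I$, put
\[d_\gamma(L)=\min\bigl\{w(\gamma+\alpha_{i_1}+\dots+\alpha_{i_s})\ \big|\ e(\bi)L\neq0,\ 0\leqslant s\leqslant|\theta|\bigr\}.\]
\end{defn}

\begin{lem}\label{distinct}
We have $d_{\beta+k\delta}(D^{\lambda/\mu})=k$ for all $k\in\Z$. If $(\sigma,\tau)$ is a Kleshchev pair such that $\tau$ and $\mu$ have the same core and $D^{\sigma/\tau}\cong D^{\lambda/\mu}$, then $(\sigma,\tau)=(\lambda,\mu)$.
\end{lem}

\begin{proof}
Let $\bi$ be a residue sequence of $D^{\lambda/\mu}$. By \eqref{test}, $F_\bi$ is non-zero on $H_\beta$-mod, so it visits only contents of non-negative weight. By \eqref{test} and Lemma \ref{summand}, some such word visits a content of weight $0$. Hence $d_\beta(D^{\lambda/\mu})=0$, and the first statement follows from \eqref{weights}.

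In the second statement $\cont\tau=\beta+k\delta$ for some $k$, and the first statement forces $k=0$. By Proposition \ref{radical}, the two heads are then isomorphic as $C_{\beta,\theta}$-modules. So $\Phi^{\sigma,\tau}\cong\Phi^{\lambda,\mu}$, which gives $\sigma=\lambda$ and $\tau=\mu$.
\end{proof}

\section{Crystal operators on $D^{\lambda/\mu}$}

Our next task is to show that every simple module has the form $D^{\lambda/\mu}$. We begin by matching the crystal operators on $\lambda$ and $\mu$ with those on $D^{\lambda/\mu}$.

\begin{lem}\label{crystal}
Let $(\lambda,\mu)$ be a Kleshchev pair and put $L=D^{\lambda/\mu}$.
\begin{enumerate}
\item If $\varphi_i(\lambda)>0$ or $\eps_i(\mu)=0$, then $\eps_i(L)=\eps_i(\lambda)$ and
\[\tf_i^sL\cong D^{\tf_i^s\lambda/\mu}\qquad\text{for }-\eps_i(\lambda)\leqslant s\leqslant\varphi_i(\lambda).\]
\item If $\eps_i(\mu)>0$ or $\varphi_i(\lambda)=0$, then $\eps_i^*(L)=\varphi_i(\mu)$ and
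\[(\tf_i^*)^sL\cong D^{\lambda/\te_i^s\mu}\qquad\text{for }-\varphi_i(\mu)\leqslant s\leqslant\eps_i(\mu).\]
\end{enumerate}
\end{lem}

\begin{proof}
All the pairs which appear are Kleshchev, by Lemma \ref{strings}.

For the first part, let $\nu^0,\nu^1,\dots$ be the $i$-string through $\lambda$, listed from the top, and put $L_c=D^{\nu^c/\mu}$. It suffices to show that $\eps_i(L_c)=c$ and $\te_i^cL_c\cong L_0$.

Suppose that a residue sequence $\bj$ of $L_c$ ends with $s$ copies of $i$. By \eqref{test}, $P^{\nu^c}=\Phi^{\nu^c,\mu}(D^\mu)$ is a summand of $F_\bj D^\mu$. By adjunction $E_i^sD^{\nu^c}\neq0$, and so $s\leqslant c$. Thus $\eps_i(L_c)\leqslant c$.

Now let $\theta=\cont(\nu^0/\mu)$, and choose an idempotent $x\in R_\theta$ which acts as zero on every simple module except $L_0$, and is non-zero on $L_0$. By (S3) and \eqref{test},
\[\Phi^{\nu^c,\mu}\ \big|\ F_i^c\,\Phi^{\nu^0,\mu}\ \big|\ F_i^c(F_\theta x)=F_{\theta+c\alpha_i}(x\otimes1).\]
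So $(x\otimes1)L_c\neq0$, by \eqref{test} again. That is, $L_0$ is a composition factor of $1_{\theta,c\alpha_i}L_c$. Hence $\eps_i(L_c)=c$, and (R1) gives $\te_i^cL_c\cong L_0$.

For the second part, let $\nu^0,\nu^1,\dots$ be the $i$-string through $\mu$, now listed from the bottom, and put $L_c=D^{\lambda/\nu^c}$. Suppose that a residue sequence $\bj$ of $L_c$ begins with $s$ copies of $i$. Then $F_\bj D^{\nu^c}\neq0$ by \eqref{test}, and so $s\leqslant\varphi_i(\nu^c)=c$.

Take $\theta=\cont(\lambda/\nu^0)$ and choose $x$ as before. Since $P^{\nu^c}\mid E_i^cP^{\nu^0}$, we have
\[\Phi^{\lambda,\nu^c}\ \big|\ \Phi^{\lambda,\nu^0}F_i^c\ \big|\ (F_\theta x)F_i^c=F_{c\alpha_i+\theta}(1\otimes x).\]
As above, it follows that $\eps_i^*(L_c)=c$ and $(\te_i^*)^cL_c\cong L_0$.
\end{proof}

\begin{defn}
Let $L$ be a simple $R_\theta$-module and let $\beta\in\Z^I$. We say that $(L,\beta)$ is \emph{realised} if $L\cong D^{\lambda/\mu}$ for some Kleshchev pair with $\cont\mu\in\beta+\Z\delta$.
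\end{defn}

\begin{lem}\label{moves}
Let $L$ be a simple $R_\theta$-module, and put $a=r_i(\beta)$ and $b=r_i(\beta+\theta)$. Then $(L,\beta)$ is realised in each of the following situations.
\begin{enumerate}
\item $c=\eps_i(L)$ is at least $\max(1,-b)$, and $(\te_i^cL,\beta)$ is realised.
\item $c=\eps_i^*(L)$ is at least $\max(1,a)$, and $((\te_i^*)^cL,\beta+c\alpha_i)$ is realised.
\item For some $t\geqslant0$, the module $M=(\tf_i^*)^tL$ has $\eps_i(M)=-b$, and $(M,\beta-t\alpha_i)$ is realised.
\item For some $t\geqslant0$, the module $M=\tf_i^tL$ has $\eps_i^*(M)=a$, and $(M,\beta)$ is realised.
\end{enumerate}
\end{lem}

\begin{proof}
In each case, let $(\lambda,\mu)$ be the Kleshchev pair supplied by the hypothesis.
\begin{enumerate}
\item Here $\varphi_i(\lambda)\geqslant b+2c\geqslant c>0$. Apply Lemma \ref{crystal}(1) with $s=c$.
\item Here $\eps_i(\mu)\geqslant2c-a\geqslant c>0$. Apply Lemma \ref{crystal}(2) with $s=c$.
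\item If $\varphi_i(\lambda)>0$, then Lemma \ref{crystal}(1) gives $\eps_i(M)=\eps_i(\lambda)=\varphi_i(\lambda)-b>-b$, a contradiction. So $\varphi_i(\lambda)=0$, and Lemma \ref{crystal}(2) applies. It gives $\varphi_i(\mu)=\eps_i^*(M)\geqslant t$, so we may take $s=-t$.
\item If $\eps_i(\mu)>0$, then Lemma \ref{crystal}(2) gives $\eps_i^*(M)=\varphi_i(\mu)=\eps_i(\mu)+a>a$, a contradiction. So $\eps_i(\mu)=0$, and Lemma \ref{crystal}(1) applies. It gives $\eps_i(\lambda)=\eps_i(M)\geqslant t$, so we may take $s=-t$.\qedhere
\end{enumerate}
\end{proof}

We can now prove the conjecture of \cite{aim}. The last two cases in the proof are a variant of Saito's reflections \cite{sai}.

\begin{thm}\label{complete}
Fix $\theta\in\Z_{\geqslant0}^I$ and an $e$-core $\kappa$. Let $(\lambda,\mu)$ range over the Kleshchev pairs such that $\mu$ has core $\kappa$ and $\cont(\lambda/\mu)=\theta$. Then the heads $D^{\lambda/\mu}$ of the modules $S^{\lambda/\mu}$ form a complete set of pairwise non-isomorphic simple $R_\theta$-modules.
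\end{thm}

\begin{proof}
The heads are simple by Proposition \ref{head}, and pairwise non-isomorphic by Lemma \ref{distinct}. It remains to show that every pair $(L,\beta)$ is realised. We use induction on $(|\theta|,|\kappa(\beta)|)$, ordered lexicographically. If $\theta=0$, take $\lambda=\mu=\kappa(\beta)$. So assume that $\theta\neq0$, and keep the notation $a,b$ of Lemma \ref{moves}.

First suppose that $\kappa(\beta+\theta)$ is empty, and choose $i$ with $\eps_i(L)>0$. Then $b\geqslant0$, so we are done by Lemma \ref{moves}(1) and induction.

Otherwise, we claim that $i$ can be chosen so that
\begin{equation}\label{choice}
a>b\qquad\text{or}\qquad a=b<0.
\end{equation}
Indeed, the differences $r_i(\beta)-r_i(\beta+\theta)$ sum to zero over $i\in I$. So either one of them is positive or they all vanish. In the latter case, take $i$ to be the residue of a removable node of $\kappa(\beta+\theta)$.

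By induction and the first two parts of Lemma \ref{moves}, we may assume that
\[\eps_i(L)<\max(1,-b)\qquad\text{and}\qquad\eps_i^*(L)<\max(1,a).\]
There are three cases.

\begin{enumerate}
\item Suppose $b<0<a$. Then $\eps_i(L)+\eps_i^*(L)<a-b$, contradicting (R3).

\item Suppose $a\leqslant0$. Then $b<0$ by \eqref{choice}, so $\eps_i^*(L)=0$ and $\eps_i(L)<-b$. Applying (R3) to $(\tf_i^*)^tL$ gives
\[\eps_i\bigl((\tf_i^*)^tL\bigr)\geqslant(a-b+2t)-t,\]
and the right-hand side equals $-b$ when $t=-a$. So by (R2) there is some $0\leqslant t\leqslant-a$ such that $M=(\tf_i^*)^tL$ has $\eps_i(M)=-b$.

The content of $\te_i^{-b}M$ has size $|\theta|+t+b\leqslant|\theta|$. Equality forces $t=-a=-b$, and then $\kappa(\beta-t\alpha_i)=\kappa(\beta)^{-i}$ is smaller than $\kappa(\beta)$. So $(\te_i^{-b}M,\beta-t\alpha_i)$ is realised, by induction. By Lemma \ref{moves}(1) so is $(M,\beta-t\alpha_i)$, and by Lemma \ref{moves}(3) so is $(L,\beta)$.

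\item Suppose $a>0$ and $b\geqslant0$. Then $a>b$ by \eqref{choice}, and we have $\eps_i(L)=0$ and $\eps_i^*(L)<a$. Now (R3) gives $\eps_i^*(\tf_i^tL)\geqslant a-b+t$. So by (R2) there is some $0\leqslant t\leqslant b$ such that $M=\tf_i^tL$ has $\eps_i^*(M)=a$.

The content of $(\te_i^*)^aM$ has size $|\theta|+t-a<|\theta|$. So $((\te_i^*)^aM,\beta+a\alpha_i)$ is realised, by induction. By Lemma \ref{moves}(2) so is $(M,\beta)$, and by Lemma \ref{moves}(4) so is $(L,\beta)$.\qedhere
\end{enumerate}
\end{proof}

\begin{rem}
The conjecture in \cite{aim} is stated for graded modules up to shift, and for each charge $(i,i)$. The radical of a graded module is graded, and rotating the residues reduces charge $(i,i)$ to charge $(0,0)$. So Theorem \ref{complete} proves the conjecture.
\end{rem}

\section{Simple modules for $\mathscr{C}_{l,n}$}

By Proposition \ref{radical}, it remains to decide which simple $R_\theta$-modules factor through $\bar R$.

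\begin{prop}\label{occurs}
Let $L$ be a simple $R_\theta$-module and let $\beta\in\Z^I$. The following are equivalent.
\begin{enumerate}
\item $L$ is the restriction of a simple $C_{\beta,\theta}$-module.
\item $L$ is a composition factor of some $S^{\sigma/\tau}$ with $\cont\tau=\beta$.
\item $d_\beta(L)\geqslant0$.
\item $L\cong D^{\lambda/\mu}$ for a Kleshchev pair such that $\beta=\cont\mu+k\delta$ with $k\geqslant0$.
\end{enumerate}
\end{prop}

\begin{proof}
The simple $\bar R$-modules are the composition factors of the faithful module $1_{\beta,\theta}H_{\beta+\theta}$. So (1) and (2) are equivalent, by Proposition \ref{radical}, (S1) and (S2). If (2) holds, then every residue sequence of $L$ comes from a standard $\sigma/\tau$-tableau, which gives (3). Theorem \ref{complete} and Lemma \ref{distinct} show that (3) implies (4).

To see that (4) implies (2), let $\mathcal{F}$ be the rational vector space with basis the set of all partitions. Let $f_i$ be the operator which adds an $i$-node in all possible ways. By (R4) and (S2), there is a linear combination $u_L$ of the products $f_{i_m}\cdots f_{i_1}$, for $\bi\in I^\theta$, such that
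\[u_L\tau=\sum_\sigma[S^{\sigma/\tau}:L]\,\sigma\qquad\text{for every partition }\tau.\]
Identify partitions with Schur functions, and let $h$ be multiplication by the $e$th power sum. Then $h$ is injective. By the Murnaghan--Nakayama rule it adds a rim $e$-hook, with a sign, in all possible ways. In terms of the usual action of infinite matrices on beta-sets,
\[h=\sum_{c\in\Z}\mathsf{E}_{c+e,c}\qquad\text{and}\qquad f_i=\sum_{c\equiv i}\mathsf{E}_{c,c-1},\]
so $h$ commutes with each $f_i$. If (4) holds then $u_L\mu\neq0$, and therefore $u_Lh^k\mu=h^ku_L\mu\neq0$. Since $h^k\mu$ is a combination of partitions of content $\beta$, (2) follows.
\end{proof}

\begin{defn}
For a Kleshchev pair $(\lambda,\mu)$ and $k\geqslant0$, put $\beta=\cont\mu+k\delta$ and $\theta=\cont(\lambda/\mu)$. We write $D^{\lambda/\mu}_k$ for the simple $C_{\beta,\theta}$-module whose restriction to $R_\theta$ is $D^{\lambda/\mu}$.
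\end{defn}

\begin{eg}
Let $e=3$, $l=3$ and $n=5$. For $k=0$, the Kleshchev pairs give the skew diagrams
\[(3,2)/(2,1),\qquad(3,1^2)/(2,1),\qquad(3,1^2)/(1^3),\qquad(2,1^3)/(1^3).\]
For $k=1$ they give $(2)/\varnothing$ and $(1^2)/\varnothing$. The six heads are one-dimensional, with residue sequences $20$, $21$, $12$, $10$, $01$ and $02$ respectively.
\end{eg}

For symmetric groups, $k$ has a $p$-local meaning. Let $D$ be a simple $\mathscr{C}_{l,n}$-module, and let $f\in\mathscr{C}_{l,n}$ be a primitive idempotent with $fD\neq0$. A \emph{defect group} of $D$ is a $p$-subgroup $Q\leqslant\Sym_l$ which is maximal subject to $\Br_Q(f)\neq0$, where $\Br_Q$ is the Brauer homomorphism.

\begin{prop}\label{defect}
Suppose $q=1$ and $\F$ is algebraically closed of characteristic $p=e$. Let $(\lambda,\mu)$ be a Kleshchev pair with $|\lambda|=n-pk$ and $|\mu|=l-pk$, where $k\geqslant0$.
\begin{enumerate}
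\item A Sylow $p$-subgroup of $\Sym_{pk}$ is a defect group of $D^{\lambda/\mu}_k$.
\item If $k=0$, then for all $\tau\subseteq\sigma$ with $\cont\tau=\cont\mu$ and $\cont\sigma=\cont\lambda$,
\[[S^{\sigma/\tau}:D^{\lambda/\mu}]=[S^\sigma:D^\lambda]\,[S^\tau:D^\mu].\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $\beta=\cont\mu+k\delta$, and write $b_\gamma$ for the block idempotent of content $\gamma$. Let $\mathcal{H}$ be the degenerate affine Hecke algebra of degree $n-l$. For $0\leqslant pj\leqslant l$ there is a homomorphism $\pi_j:\mathcal{H}\to\mathscr{C}_{l-pj,n-pj}$, which sends the generators to the basic transpositions and the Jucys--Murphy elements of the last $n-l$ letters. The formulae of \cite{bk1} identify $D^{\lambda/\mu}$ with a simple $\mathcal{H}$-module, independently of $j$.

Choose $x\in\mathcal{H}$ whose image in $\mathcal{H}/\bigcap_j\ker\pi_j$ is a primitive idempotent not annihilating $D^{\lambda/\mu}$. By Proposition \ref{radical}, $f=\pi_0(x)b_\beta$ is a primitive idempotent belonging to $D_k^{\lambda/\mu}$.

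Let $Q\leqslant\Sym_l$ be a $p$-subgroup which moves exactly $pj$ letters. Its centraliser in $\Sym_n$ is $C_{\Sym_{pj}}(Q)\times\Sym_{n-pj}$. Checking on generators gives $\Br_Q\pi_0(x)=1\otimes\pi_j(x)$, and $\Br_Q(b_\beta)=1\otimes b_{\beta-j\delta}$ by \cite{puig}. So
\[\Br_Q(f)=1\otimes\pi_j(x)b_{\beta-j\delta}.\]
By Proposition \ref{occurs} and Lemma \ref{distinct}, this is non-zero if and only if $j\leqslant k$. The first part follows.

For the second part, take a $p$-modular system $(K,\mathcal{O},\F)$. The centraliser of $\Sym_l$ in $\mathcal{O}\Sym_n$ has a basis of orbit sums, so $f$ lifts to an idempotent $\hat f$ in it. The bimodule $\mathcal{O}\Sym_n\hat f$ lifts the projective bimodule $\Hom_\F(P^\mu,P^\lambda)$. By Brauer reciprocity, it contains the ordinary character labelled by $(\sigma,\tau)$ with multiplicity $[S^\sigma:D^\lambda][S^\tau:D^\mu]$.

This multiplicity is also the rank of $\hat f$ on $\Hom_{K\Sym_l}(S^\tau_K,S^\sigma_K)$, which is the multiplicity of $D^{\lambda/\mu}$ in a modular reduction of that module. Young's seminormal form and (S2) show that such a reduction has the same character as $S^{\sigma/\tau}$. Now apply (R4).
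\end{proof}

Combining \eqref{sum}, Proposition \ref{radical}, Theorem \ref{complete}, Proposition \ref{occurs} and (R4), we arrive at our classification.

\begin{thm}\label{main}
Let $\F$ be any field, suppose that $\mathscr{H}_n$ has quantum characteristic $e\geqslant2$, and let $0\leqslant l\leqslant n$. Then the modules $D^{\lambda/\mu}_k$, where $k\geqslant0$ and $\lambda,\mu$ are $e$-restricted partitions with
\[|\lambda|=n-ek,\qquad|\mu|=l-ek,\qquad\roof(\mu)\subseteq\base(\lambda),\]
form a complete set of pairwise non-isomorphic simple $\mathscr{C}_{l,n}$-modules. Each of them is absolutely simple.
\end{thm}

\end{document}
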